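\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
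\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\wcG}{\widetilde{\mathcal{G}}}
\newcommand{\wU}{\widetilde{U}}
\newcommand{\tob}{\widetilde{\operatorname{ob}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pinf}{\mathrm{pi}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Map}{Map}

\title[Infinite loop spaces and the classification of $\Gamma$-kernels]{Infinite loop spaces and the classification\\ of $\Gamma$-kernels on Kirchberg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a unital Kirchberg algebra and $\Gamma$ a countable group. We attach to each $\Gamma$-kernel on $A$ a homotopy class of maps from $\cB\Gamma$ to a refinement $\cX_A$ of the classifying space of the crossed module $PU(A)\to\Aut(A)$. Every homotopy class arises from an injective kernel, and the invariant is complete for all $A$ if and only if $\Gamma$ is amenable and torsion-free. For strongly self-absorbing $A$ the space $\cX_A$ is an infinite loop space, so for such groups the kernels themselves form a cohomology group. This strengthens a theorem of Pennig and Tridimas and proves two conjectures of Izumi without their finiteness hypotheses. The analytic input is a Kirchberg--Phillips theorem for anomalous actions of amenable groups, which we deduce from the work of Gabe and Szab\'o by passing to a locally compact extension of $\Gamma$.
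\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A $\Gamma$-kernel on a unital simple $C^*$-algebra $A$ is a homomorphism from a countable group $\Gamma$ to $\Out(A)$. We write $\cF_A(\Gamma)$ for the set of conjugacy classes of injective $\Gamma$-kernels. For the hyperfinite II$_1$ factor and amenable $\Gamma$, the theorems of Connes, Jones and Ocneanu identify the analogous set with $H^3(\Gamma,\T)$. For Kirchberg algebras one expects homotopy theory to enter. Indeed, by Gabe--Szab\'o \cite{GS} and Meyer \cite{Me}, outer \emph{actions} of a torsion-free amenable group on a stable Kirchberg algebra $B$ are classified by $[\cB\Gamma,\cB\!\Aut(B)]$.

Much less is known about kernels. Izumi \cite{Iz} refined the lifting obstruction to a class $\tob\in H^3(\Gamma,K_0^\#(A))$, where $K_0^\#(A)$ is an extension of $\T$ by $K_0(A)$. For strongly self-absorbing (SSA) Kirchberg algebras with the UCT he made the following conjectures, and proved them for $\Gamma=\Z^n$.
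\begin{enumerate}[(C1)]
\item If $A\not\cong\cO_2$ and the cohomology of $\Gamma$ satisfies a suitable finiteness condition, then $\tob$ takes every value \cite[Section~3]{Iz}.
\item If $\Gamma$ is amenable and $\cB\Gamma$ has a finite model, then $\cF_A(\Gamma)$ is a group under the tensor product, and it is an extension
\[
0\to\ker\delta_1\to\cF_A(\Gamma)\xrightarrow{\ \tob\ }H^3(\Gamma,K_0^\#(A))\to0
\]
\cite[Section~4]{Iz}. Here $\delta_1\colon\bar E^1_A(\cB\Gamma)\to H^3(\Gamma,K_0(A))$ is the primary obstruction on the Dadarlat--Pennig group \cite{DP}.
\end{enumerate}
Izumi also proved exactness at the first two terms in (C2). Kitamura \cite{Kit} realised all values of $\tob$ for finite cyclic groups on the Cuntz algebras $\cO_n$, and Gir\'on Pacheco and Szab\'o \cite{GPS} classified anomalous actions of finite groups with the Rokhlin property.

Gir\'on Pacheco, Izumi and Pennig \cite{GIP} described cocycle actions and kernels through the crossed modules $\cG_A$, $P\cG_A$ and $\wcG_A$, given by the maps from $U(A)$, $PU(A)$ and $\wU(A)$ to $\Aut(A)$. In particular they constructed a map
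\begin{equation}\label{eq:GIP}
\cF_A(\Gamma)\to[\cB\Gamma,\cB^DP\cG_A].\tag{$*$}
\end{equation}
Pennig and Tridimas \cite{PT} then proved that, for SSA $A$, the classifying spaces of these crossed modules are infinite loop spaces, assuming $U(A)$ connected in the case of $\wcG_A$. Thus \eqref{eq:GIP} takes values in a cohomology group. Their theorem leaves open which classes occur and what a class says about the kernel.

We answer both questions for Kirchberg algebras. The target of \eqref{eq:GIP} is slightly too small, because it treats the scalars as a topological group. Dividing by the \emph{discrete} circle instead gives a space $\cX_A$ and a lift $\Inv\colon\cF_A(\Gamma)\to[\cB\Gamma,\cX_A]$ of \eqref{eq:GIP}.

\begin{mainthm}\label{thmA}
Let $\Gamma$ be a countable group.
\begin{enumerate}[(i)]
\item $\Inv\colon\cF_A(\Gamma)\to[\cB\Gamma,\cX_A]$ is surjective for every unital Kirchberg algebra $A$.
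\item If $\Gamma$ is amenable and torsion-free, it is bijective for every such $A$.
\item For all other $\Gamma$ it fails to be injective for $A=\cO_2$.
\end{enumerate}
\end{mainthm}

Neither the UCT nor self-absorption is assumed here. For SSA algebras we obtain the following strengthening of the main theorem of \cite{PT}. Throughout, $\wU(A)$ is the universal cover of the identity component of $U(A)$.

\begin{mainthm}\label{thmB}
Let $A$ be an SSA $C^*$-algebra.
\begin{enumerate}[(i)]
\item The tensor product makes $\cX_A$, $\cB^D\cG_A$, $\cB^DP\cG_A$ and $\cB^D\wcG_A$ the infinite loop spaces of connective spectra $x_A$, $g_A$, $pg_A$ and $\tilde g_A$. The last is the $3$-connected cover of $g_A$, there are fibre sequences
\[
g_A\to x_A\to\Sigma^3H\T,\qquad \Sigma^3H\R\to x_A\to pg_A,
\]
and $\Inv$ is additive.
\item If $A$ is purely infinite and $\Gamma$ is amenable and torsion-free, then $\cF_A(\Gamma)$ is a group isomorphic to $x_A^0(\cB\Gamma)$, and \eqref{eq:GIP} lies in an exact sequence
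\[
H^3(\Gamma,\R)\to\cF_A(\Gamma)\to[\cB\Gamma,\cB^DP\cG_A]\to H^4(\Gamma,\R).
\]
\item If $A$ satisfies the UCT, then $x_A\simeq\Sigma^3HK_0^\#(A)\vee\tilde g_A$. If $A$ is also purely infinite, then $\tob$ is surjective for every countable $\Gamma$, and for amenable torsion-free $\Gamma$
\[
\cF_A(\Gamma)\cong H^3(\Gamma,K_0^\#(A))\oplus\ker\delta_1 .
\]
\end{enumerate}
\end{mainthm}

So (C1) and (C2) hold with no finiteness condition, and the extension in (C2) splits. We do not classify kernels on stably finite algebras.

The main step towards Theorem~\ref{thmA}(ii) is a Kirchberg--Phillips theorem for anomalous actions of all countable amenable groups (Theorem~\ref{thm:KP}). A $KK$-theory and a stable uniqueness theorem for such actions are available \cite{AKK,GKN}, but we take a different route. As in Jones' work \cite{Jo}, we trivialise the $3$-cocycle on an extension $G$ of $\Gamma$. We choose the kernel $N$ of this extension to be \emph{compact}. The theorems of \cite{GS} apply to $G$, and averaging over $N$ brings their conclusions back to $\Gamma$. The passage between bundles and actions follows Meyer's idea \cite{Me} of tensoring with a proper algebra. For surjectivity we replace the Higson--Kasparov algebra by an inductive limit in the spirit of \cite{HKT}, which exists for every countable group.

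Section~\ref{sec:prelim} lists the results we quote and defines $\cX_A$. Section~\ref{sec:G} introduces $G$, and Section~\ref{sec:KP} contains the Kirchberg--Phillips theorem. Theorems~\ref{thmA} and~\ref{thmB} are proved in Sections~\ref{sec:class} and~\ref{sec:loop}. The proofs of the technical lemmas are collected in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Conventions}
Apart from multiplier algebras and ultrapowers, $C^*$-algebras are separable. We write $U(A)$ for the unitary group of $M(A)$ with the strict topology; it is contractible if $A$ is stable. Spaces of $*$-homomorphisms carry the point-norm topology. As coefficient groups, $\T$ and $\R$ are discrete. Homotopy classes are free. Kasparov products are written as compositions. Correspondences have nondegenerate left action, and are called proper if this action is by compact operators.

\subsection{Kirchberg algebras and their actions}
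Let $\cO$ denote $\cO_\infty$ with generators $s_{g,n}$ ($g\in\Gamma$, $n\geq1$) and the outer action $\delta_h(s_{g,n})=s_{hg,n}$. For a second countable locally compact group $G$, let $\cO_G$ be the infinite tensor power of $\cO_\infty$ with the quasi-free action given by $L^2(G)\otimes\ell^2$. Tensoring with $\cO_G$ makes any action isometrically shift-absorbing in the sense of \cite{GS}. The units $\C\to\cO$ and $\C\to\cO_G$ are equivariant $KK$-equivalences by \cite[Theorem~4.4, Remark~4.10(2)]{Pi}. (For the infinite tensor power, the vacuum state gives equivariant conditional expectations, so the inductive system is admissible in the sense of \cite{MN}.)

A \emph{cocycle embedding} $(\varphi,w)\colon D\to C$ of $G$-algebras is an injective $*$-homomorphism together with a cocycle $w\colon G\to U(C)$ such that $\Ad(w_g)\circ g\circ\varphi=\varphi\circ g$. Its $KK^G$-class is that of the Hilbert module $C$ with left action $\varphi$ and $G$-action $\xi\mapsto w_g\,g(\xi)$.

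\begin{thm}[{\cite[Theorems~5.5--5.8]{GS}}]\label{thm:GS}
Let $G$ be amenable, $D$ a nuclear $G$-algebra and $C$ a Kirchberg $G$-algebra.
\begin{enumerate}[(a)]
\item Every class in $KK^G(D,C\otimes\cO_G\otimes\cK)$ comes from a cocycle embedding. If equivariant embeddings $\varphi,\psi$ have the same class, there are unitaries $z_k$ in the unitisation with $\Ad(z_k)\varphi\to\psi$ and $\|g(z_k)-z_k\|\to0$ uniformly on compact subsets of $G$.
\item Let $G$ be discrete, $C$ and $D$ unital, and the action on $C$ outer. Every class in $KK^G(D,C)$ sending $[1_D]$ to $[1_C]$ comes from a unital cocycle embedding. If two of these, $(\varphi,w)$ and $(\varphi',w')$, have the same class, there are $z_k\in U(C)$ with $\Ad(z_k)\varphi\to\varphi'$ and $z_kw_g\,g(z_k)^*\to w'_g$ for all $g$.
\end{enumerate}
\end{thm}

Write $\Emb(D,B)$ for the space of nondegenerate injective $*$-homomorphisms. The next lemma repackages the non-equivariant classification.

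\begin{lemma}\label{lem:emb}
Let $B,B'$ be stable Kirchberg algebras.
\begin{enumerate}[(a)]
\item Let $D$ be stable and nuclear, and let $f\in\Emb(D,B)$ be a $KK$-equivalence. Then $\theta\mapsto\theta f$ is a weak equivalence from $\Iso(B,B')$ to the space of $KK$-equivalences in $\Emb(D,B')$.
\item If $\cQ$ is $\cK$, a matrix algebra, or a Kirchberg algebra $KK$-equivalent to $\C$, then $\Aut(B)\to\Aut(\cQ\otimes B)$ is a weak equivalence.
\end{enumerate}
\end{lemma}
\begin{proof} In the appendix. \end{proof}

\subsection{The space \texorpdfstring{$\cX_A$}{XA}}
Let $A$ be simple. A \emph{lift} of a $\Gamma$-kernel consists of automorphisms $\alpha_g$ representing it and unitaries $u_{g,h}$ with $\alpha_g\alpha_h=\Ad(u_{g,h})\alpha_{gh}$, normalised by $\alpha_1=\id$ and $u_{1,g}=u_{g,1}=1$. The equation
\[
\alpha_g(u_{h,k})u_{g,hk}=\omega(g,h,k)\,u_{g,h}u_{gh,k}
\]
defines its \emph{cocycle} $\omega\in Z^3(\Gamma,\T)$.

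\begin{defn}\label{def:X}
Let $X_A$ be the bisimplicial set whose $(p,q)$-simplices are the families
\[
\alpha_{ij}\in C(\Delta^q,\Aut(A)),\qquad u_{ijk}\in C(\Delta^q,U(A))\qquad(0\leq i\leq j\leq k\leq p)
\]
with $\alpha_{ii}=\id$, $u_{iij}=u_{ijj}=1$, and
\[
\alpha_{ij}\alpha_{jk}=\Ad(u_{ijk})\alpha_{ik},\qquad\alpha_{ij}(u_{jkl})u_{ijl}=\omega_{ijkl}\,u_{ijk}u_{ikl}
\]
for some \emph{constants} $\omega_{ijkl}\in\T$. Put $\cX_A=|X_A|$.
\end{defn}

The part $Y_A\subset X_A$ where $\omega=1$ is the levelwise singular complex of the Duskin nerve of $\cG_A$. We use $|Y_A|$ as our model of $\cB^D\cG_A$, and do likewise for the other crossed modules.

Let $L$ be the contractible simplicial group of normalised $\T$-valued $2$-cochains on $\Delta^p$. Its subgroup of cocycles is $K(\T,2)$, with quotient $K(\T,3)$, the group of $3$-cocycles. The group $L$ acts freely on $X_A$ by multiplying the $u_{ijk}$, and this multiplies $\omega$ by the coboundary. Every $3$-cocycle on $\Delta^p$ is a coboundary, so $X_A=Y_A\times_{K(\T,2)}L$. Hence we have a Serre fibration
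\begin{equation}\label{eq:fib}
\cB^D\cG_A\to\cX_A\xrightarrow{\ \omega\ }K(\T,3).
\end{equation}
The quotient $X_A/L$, which is weakly equivalent to $X_A$, is the Duskin nerve of the simplicial crossed module $C(\Delta^\bullet,U(A))/\T\to C(\Delta^\bullet,\Aut(A))$.

The map from the row $q=0$ of $X_A$ to the nerve of $\Out(A)$ is a trivial Kan fibration. Indeed, one fills a $1$-simplex by choosing $\alpha_{01}$ and a $2$-simplex by choosing $u_{012}$, and higher boundaries have unique fillers because $M(A)$ has trivial centre. A lift of a kernel is the same as a simplicial map from the nerve of $\Gamma$ to this row. Its homotopy class therefore depends only on the conjugacy class of the kernel. This defines
\[
\Inv\colon\cF_A(\Gamma)\to[\cB\Gamma,\cX_A].
\]
For unital $A$, passing to $PU(A)$ gives a map $\cX_A\to\cB^DP\cG_A$, which turns $\Inv$ into \eqref{eq:GIP}.

For stabilisations of a unital algebra $A$, a superscript $0$ means that we only allow automorphisms fixing $[1_A]\in K_0(A)$. The following is a variant of \cite[Theorem~4.15]{GIP}.

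\begin{lemma}\label{lem:morita}
For a unital Kirchberg algebra $A$, stabilisation induces an isomorphism $\Out(A)\cong\Out^0(A\otimes\cK)$ and a weak equivalence $\cX_A\to\cX^0_{A\otimes\cK}$ over $K(\T,3)$.
\end{lemma}
\begin{proof} In the appendix. \end{proof}

\section{Anomalous actions and a locally compact group}\label{sec:G}

Fix a normalised cocycle $\omega\in Z^3(\Gamma,\T)$.

\subsection{\texorpdfstring{$\omega$}{omega}-algebras}
Let $\Gamma$ act on the compact group $H=\T^\Gamma$ by left translation, and let $N=H/\T$ be the quotient by the constants. Define $c(g,g')\in H$ by $c(g,g')(gg'x)=\overline{\omega(g,g',x)}$. The cocycle identity for $\omega$ reads
\begin{equation}\label{eq:c}
(g\cdot c(g',g''))\,c(g,g'g'')=\omega(g,g',g'')\,c(g,g')\,c(gg',g'').
\end{equation}
So $c$ is a $2$-cocycle with values in $N$. Let $G=N\times_c\Gamma$ be the corresponding extension, with $N$ as a compact open subgroup. It is second countable and locally compact, and it is amenable if $\Gamma$ is. We regard $\Gamma$-algebras as $G$-algebras.

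\begin{defn}
An \emph{$\omega$-algebra} is a $G$-algebra $(C,\gamma)$ with projections $p_x\in M(C)$, $x\in\Gamma$, that sum strictly to $1$ and satisfy
\[
\gamma_g(p_x)=p_{gx},\qquad\gamma_{[h]}=\Ad(v_h),\quad\text{where }v_h=\sum_xh(x)p_x\quad(h\in H).
\]
A \emph{morphism} is a nondegenerate equivariant $*$-homomorphism preserving each $p_x$. We write $\varphi\approx\psi$ if $\Ad(z_k)\varphi\to\psi$ for some $G$-invariant unitary multipliers $z_k$.
\end{defn}

The action amounts to automorphisms $\gamma_g$, $g\in\Gamma$, with $\gamma_g(p_x)=p_{gx}$ and $\gamma_g\gamma_{g'}=\Ad(v_{c(g,g')})\gamma_{gg'}$. The tensor product of an $\omega$-algebra with a $\Gamma$-algebra is an $\omega$-algebra. Invariant multipliers commute with every $p_x$, and $\approx$ is an equivalence relation compatible with composition. Since $N$ acts trivially on $p_1Cp_1$, each unitary $y$ of this corner extends to the invariant unitary
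\[
\hat y=\sum_{x\in\Gamma}\gamma_x(y).
\]

For any algebra $A$ put $\hat A=A\otimes\cK(\ell^2\Gamma)$ and $p_x=1\otimes e_{x,x}$. The next formula is the Packer--Raeburn stabilisation trick \cite{PR}.

\begin{const}\label{const:hat}
Let $(\alpha,u)$ be a lift with cocycle $\omega$ of a kernel on $A$. Put
\[
W_g=\sum_xu_{g,x}^*\otimes e_{gx,x},\qquad\hat\alpha_g=\Ad(W_g)\circ(\alpha_g\otimes\id).
\]
From $u_{g,g'x}^*\,\alpha_g(u_{g',x})^*\,u_{g,g'}=\overline{\omega(g,g',x)}\,u_{gg',x}^*$ we get
\begin{equation}\label{eq:W}
W_g\,\alpha_g(W_{g'})\,u_{g,g'}\,W_{gg'}^*=v_{c(g,g')}.
\end{equation}
Hence $(\hat A,\hat\alpha)$ is an $\omega$-algebra.
\end{const}

An automorphism of $\hat A$ that fixes all $p_x$ differs by an inner one from $\theta\otimes\id$, where $\theta$ is its restriction to $A=p_1\hat Ap_1$. So two kernels with isomorphic $\omega$-algebras are conjugate.

The following lemma is a form of the Pimsner--Kumjian construction, as used in \cite{Me,Kit}.

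\begin{lemma}\label{lem:pi}
Every nonzero nuclear $\omega$-algebra $C$ has an injective morphism $C\to C^{\pinf}$ that is a $KK^G$-equivalence, where $C^{\pinf}$ is a Kirchberg $\omega$-algebra on which each $g\in\Gamma\setminus\{1\}$ acts by an outer automorphism. The same holds for $\Gamma$-algebras, nondegenerate equivariant maps and $KK^\Gamma$.
\end{lemma}
\begin{proof} In the appendix. \end{proof}

\subsection{\texorpdfstring{$\omega$}{omega}-bundles}
For a stable Kirchberg algebra $B$ let
\[
\cM_g(B)=\{\theta\in\Aut(\hat B):\theta(p_x)=p_{gx}\text{ for all }x\},\qquad\cM(B)=\coprod_{g\in\Gamma}\cM_g(B).
\]
By \eqref{eq:c}, the product $\theta*\theta'=\Ad(v_{c(g,g')})^{-1}\theta\theta'$ for $\theta\in\cM_g$, $\theta'\in\cM_{g'}$ makes $\cM(B)$ a topological group. It is an extension of $\Gamma$ by $\cM_1(B)$.

A nondegenerate map $\hat D\to\hat B$ preserving the $p_x$ is determined by its restriction $D\to B$ and by the images of the $e_{x,1}$. These are given by arbitrary unitaries, so
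\begin{equation}\label{eq:framed}
\{\varphi\in\Emb(\hat D,\hat B):\varphi(p_x)=p_x\text{ for all }x\}\cong\Emb(D,B)\times\prod_{x\neq1}U(B),
\end{equation}
and similarly for isomorphisms. The second factor is contractible. In particular $\Aut(B)\to\cM_1(B)$ is a homotopy equivalence.

\begin{defn}
An \emph{$\omega$-bundle} with fibre $\hat B$ is a family of continuous maps $a_g\colon\cE\Gamma\to\cM_g(B)$ with $a_{gg'}(z)=a_g(g'z)*a_{g'}(z)$. An isomorphism $a\to a'$ is a continuous map $\Phi\colon\cE\Gamma\to\cM_1(B)$ with $\Phi(gz)a_g(z)=a'_g(z)\Phi(z)$.
\end{defn}

Constant $\omega$-bundles are the $\omega$-algebra structures on $\hat B$. As $\cE\Gamma$ is contractible, $\omega$-bundles describe the principal $\cM(B)$-bundles over $\cB\Gamma$ whose induced $\Gamma$-bundle is identified with $\cE\Gamma$. They are thus classified by homotopy classes of sections of the fibration associated with $\cB\cM(B)\to\cB\Gamma$.

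\begin{prop}\label{prop:bundles}
Let $A$ be a unital Kirchberg algebra and $B=A\otimes\cK$. Vertical homotopy classes of lifts of $\omega\colon\cB\Gamma\to K(\T,3)$ to $\cX_A$ correspond bijectively to $\omega$-bundles with values in $\cM^0(B)$, up to isomorphisms with values in $\cM_1^0(B)$. A constant bundle corresponds to a map representing $\Inv$ of the kernel it induces on $A$. The map given by a lift $(\alpha,u)$ with cocycle $\omega$ corresponds to the constant bundle $\hat\alpha\otimes\id_\cK$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:morita} we may replace $\cX_A$ by $\cX^0_{\hat B}$. To $\theta_1,\dots,\theta_p\in C(\Delta^q,\cM^0)$ lying over $g_1,\dots,g_p$ assign
\[
\alpha_{ij}=\theta_{i+1}*\dots*\theta_j,\qquad u_{ijk}=v_{c(g_{i+1}\cdots g_j,\;g_{j+1}\cdots g_k)}.
\]
By \eqref{eq:c} this defines a map $\cB\cM^0\to\cX^0_{\hat B}$ covering $\omega\colon\cB\Gamma\to K(\T,3)$. On homotopy fibres it induces
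\[
\cB\cM_1^0\to\cB\!\Aut^0(\hat B)\to|Y^0_{\hat B}|.
\]
The first map is a weak equivalence by \eqref{eq:framed} and Lemma~\ref{lem:emb}(b). So is the second, since the space of $p$-simplices of the Duskin nerve is $\Aut^0(\hat B)^p\times U(\hat B)^{\binom p2}$ and $U(\hat B)$ is contractible. Hence the square is homotopy cartesian, which gives the bijection.

A constant bundle $\gamma$ is sent to the lift $(\gamma,v_c)$ of its kernel. For the last claim, choose paths $W_g^t$ from $1$ to $W_g\otimes1$ in $U(\hat B)$, with $W_1^t=1$. Perturbing the stabilisation of $(\alpha,u)$ by $W^t$ gives a path of lifts, all with cocycle $\omega$. By \eqref{eq:W} it ends at $(\hat\alpha\otimes\id,v_c)$.
\end{proof}

\subsection{An idempotent on \texorpdfstring{$KK^G$}{KKG}}
Let $C$ and $C'$ be two $\omega$-algebras, or two $\Gamma$-algebras, in which case we put $v_h=1$. On a $G$-correspondence $\sE$ from $C$ to $C'$ the formula
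\begin{equation}\label{eq:sigma}
\sigma_{[h]}(\xi)=v_h^*\,([h]\cdot\xi)\,v_h
\end{equation}
defines a unitary representation of $N$. It commutes with $C$ and is normalised by $G$. Let $P=\int_N\sigma_n\,dn$ be the projection onto its fixed vectors.

\begin{lemma}\label{lem:eps}
The assignment $(\sE,T)\mapsto(P\sE,PTP)$ on Kasparov cycles defines an idempotent map $\eps$ on $KK^G(C,C')$. For $\Gamma$-algebras it factors through a map to $KK^\Gamma(C,C')$, also written $\eps$. Moreover:
\begin{enumerate}[(a)]
\item If $x$ is the class of a proper correspondence on which $\sigma$ is trivial, for instance of a morphism, then $\eps(x)=x$, $\eps(y\circ x)=\eps(y)\circ x$ and $\eps(x\circ y)=x\circ\eps(y)$.
\item $\eps$ commutes with the exterior product with $1_D$, where $D$ is a $\Gamma$-algebra, or where $D$ is an $\omega$-algebra and $C,C'$ are $\Gamma$-algebras.
\end{enumerate}
\end{lemma}
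\begin{proof} In the appendix. \end{proof}

\section{A Kirchberg--Phillips theorem for anomalous actions}\label{sec:KP}

In this section $\Gamma$ is amenable and may have torsion. We fix injective $\Gamma$-kernels on unital Kirchberg algebras $A$ and $B$, with lifts having the same cocycle $\omega$. Construction~\ref{const:hat} gives $\omega$-algebras $\hat A$ and $\hat B$, and $p_1$ lies in each of them.

\begin{thm}\label{thm:KP}
The $\omega$-algebras $\hat A$ and $\hat B$ are isomorphic if and only if there is an invertible $x\in KK^G(\hat A,\hat B)$ with $\eps(x)=x$ and $x_*[p_1]=[p_1]$.
\end{thm}

We start with absorption of $\cO$. The proof for actions (see \cite{Sz}) only involves central sequences, and so it carries over.

\begin{lemma}\label{lem:abs}
Let $j_0=\id\otimes1\colon\hat B\to\hat B\otimes\cO$. There is an isomorphism of $\omega$-algebras $\theta\colon\hat B\otimes\cO\to\hat B$ with $\theta j_0\approx\id$.
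\end{lemma}
\begin{proof} In the appendix. \end{proof}

Theorem~\ref{thm:GS}(a) will produce maps into $\hat B\otimes\cO_G$. We shall move them into $\hat B\otimes\cO_G^N$, where $\cO_G^N$ is the fixed point algebra, a unital nuclear $\Gamma$-algebra. The next lemma leads from there back to $\hat B$. Let $t\in KK^G(\cO_G^N,\C)$ be the class of the inclusion into $\cO_G$ followed by the inverse of the unit, and let $j=\id\otimes1\colon\hat B\to\hat B\otimes\cO_G^N$.

\begin{lemma}\label{lem:rho}
There is an injective morphism $\rho\colon\hat B\otimes\cO_G^N\to\hat B$ with $\rho j\approx\id$, and an invertible $\kappa\in KK^G(\hat B,\hat B)$ represented by a morphism, such that $[\rho]=\kappa\circ(1\otimes\eps(t))$.
\end{lemma}
\begin{proof}
The composite of $t$ with the unit $\C\to\cO_G^N$ is $1$. By Lemma~\ref{lem:eps}(a), the same is true of $\eps(t)$ in $KK^\Gamma$. Theorem~\ref{thm:GS}(b) gives a unital cocycle embedding $(\pi,w)\colon\cO_G^N\to\cO$ whose class is $\eps(t)$ followed by the unit. Its restriction to $\C$ has the class of the unit. So, again by Theorem~\ref{thm:GS}(b), $w_g=\lim_kz_k\delta_g(z_k)^*$ for some $z_k\in U(\cO)$.

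Put $V=\sum_xp_x\otimes w_x^*$. The cocycle identity gives $g(V)=V(1\otimes w_g)$. Hence $\Pi=\Ad(V)\circ(\id\otimes\pi)$ is a morphism $\hat B\otimes\cO_G^N\to\hat B\otimes\cO$, with class $1\otimes[\pi,w]=[j_0]\circ(1\otimes\eps(t))$.

The unitaries $Z_k=\sum_xp_x\otimes\delta_x(z_k)$ are invariant, and $Z_k(1\otimes z_k^*)\to V$ strictly. Since $1\otimes z_k$ commutes with the image of $j_0$, we get $\Ad(Z_k)j_0\to\Ad(V)j_0=\Pi j$. Thus $\Pi j\approx j_0$. Take $\rho=\theta\Pi$ and $\kappa=[\theta j_0]$.
\end{proof}

\begin{prop}[Uniqueness]\label{prop:uniq}
Morphisms $\varphi,\psi\colon\hat A\to\hat B$ with the same class in $KK^G$ satisfy $\varphi\approx\psi$.
\end{prop}
\begin{proof}
Let $e\in\cK$ be a rank one projection. Apply Theorem~\ref{thm:GS}(a) to $\varphi\otimes1\otimes e$ and $\psi\otimes1\otimes e$ to get unitaries $z_k$. They asymptotically commute with $q=p_1\otimes1\otimes e$. So $qz_kq\in B\otimes\cO_G$ is asymptotically unitary, and asymptotically $N$-invariant uniformly on $N$. On this corner $N$ acts only on the second factor. Averaging over $N$ and taking polar parts gives unitaries $y_k\in B\otimes\cO_G^N$ with $\|y_k-z_kq\|\to0$.

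Since the $z_k$ are asymptotically invariant, $\|x(y_k)-z_k\,x(q)\|\to0$ for each $x\in\Gamma$. Hence $\Ad(\hat y_k)j\varphi\to j\psi$ on each $p_x\hat Ap_{x'}$, and so everywhere. Thus $j\varphi\approx j\psi$, and $\varphi\approx\rho j\varphi\approx\rho j\psi\approx\psi$.
\end{proof}

\begin{prop}[Existence]\label{prop:exist}
Every $x\in KK^G(\hat A,\hat B)$ with $\eps(x)=x$ and $x_*[p_1]=[p_1]$ is the class of a morphism.
\end{prop}
\begin{proof}
Put $x'=\kappa^{-1}\circ x$. By Lemma~\ref{lem:eps}(a) we have $\kappa\circ\eps(x')=x$, so $\eps(x')=x'$. Theorem~\ref{thm:GS}(a) gives a nonzero proper $G$-correspondence $\sE$ from $\hat A$ to $\hat B\otimes\cO_G$ whose class is $x'$ followed by the unit of $\cO_G$. (Restrict to the essential submodule to make it nondegenerate.)

Formula \eqref{eq:sigma} defines a continuous action of $N$ on $\sE$. It still commutes with $\hat A$, but it is now semilinear for the action of $N$ on $\cO_G$. Its fixed vectors form a $G$-correspondence $\sE_0$ from $\hat A$ to $\hat B\otimes\cO_G^N$, on which $\sigma$ is trivial.

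Every character $\chi$ of $N$ occurs in $L^2(G)$, so $\cO_G$ contains an isometry $s_\chi$ of weight $\chi$. If $\xi\in\sE$ has weight $\chi$, then $\xi=(\xi s_\chi^*)s_\chi$ with $\xi s_\chi^*\in\sE_0$. Vectors of pure weight span a dense subspace, so $\sE\cong\sE_0\otimes_{\hat B\otimes\cO_G^N}(\hat B\otimes\cO_G)$. Averaging rank one operators then shows that $\cK(\sE)^N=\cK(\sE_0)$, so $\sE_0$ is proper. We conclude that $(1\otimes t)\circ[\sE_0]=x'$. Applying $\eps$ gives $(1\otimes\eps(t))\circ[\sE_0]=x'$. Therefore
\[
\sF=\sE_0\otimes_\rho\hat B
\]
is a nonzero proper correspondence of class $x$ on which $\sigma$ is trivial.

The nonzero Hilbert $\hat B$-module $p_1\sF$ has compact identity and $K_0$-class $x_*[p_1]=[p_1]$. As $\hat B$ is purely infinite and simple, there is a unitary $S_1\colon p_1\sF\to p_1\hat B$. On both modules $[h]\in N$ acts by $\xi\mapsto h(1)\xi v_h^*$, so $S_1$ is $N$-equivariant. It therefore extends to a $G$-equivariant unitary $S\colon\sF=\bigoplus_xp_x\sF\to\hat B$ by $S(g\xi)=g(S_1\xi)$, and $Sp_x=p_xS$. Transporting the left action along $S$ gives the required morphism.
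\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KP}]
Necessity is clear. Given $x$, Proposition~\ref{prop:exist} provides a morphism $\varphi$ of class $x$. By Lemma~\ref{lem:eps}(a), $x\circ\eps(x^{-1})=\eps(1)=1$. So $\eps(x^{-1})=x^{-1}$, and $x^{-1}$ is the class of a morphism $\psi$. Proposition~\ref{prop:uniq} gives $\psi\varphi\approx\id$ and $\varphi\psi\approx\id$. Morphisms carry invariant unitaries to invariant unitaries, so Elliott's intertwining argument \cite[Corollary~2.3.4]{Ro} can be run with these. It yields an isomorphism that is a pointwise limit of morphisms, and hence is itself a morphism.
\end{proof}

\section{Classification of \texorpdfstring{$\Gamma$}{Gamma}-kernels}\label{sec:class}

\subsection{Surjectivity}
Here $\Gamma$ is any countable group. Let $Q=(-\infty,0)^2$.

\begin{lemma}\label{lem:P}
There is a nuclear $\Gamma$-algebra $(\cP,\tau)=\varinjlim C_0(Z_k,F_k)$, non-equivariantly $KK$-equivalent to $\C$, of the following form.
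\begin{itemize}
\item $F_k$ is a $C^*$-algebra with trivial action, and $Z_k$ is a locally compact $\Gamma$-space with an equivariant map $f_k\colon Z_k\to\cE\Gamma$.
\item There are equivariant open embeddings $Z_k\times Q\subset Z_{k+1}$ with $f_{k+1}(y,s)=f_k(y)$.
\item The connecting maps are given by $*$-homomorphisms $F_k\to C_0(Q,F_{k+1})$, followed by extension by zero.
\end{itemize}
\end{lemma}
\begin{proof} In the appendix. \end{proof}

\begin{prop}\label{prop:constant}
Every $\omega$-bundle is isomorphic to a constant one in which each $g\neq1$ acts by an outer automorphism.
\end{prop}
\begin{proof}
Let $B$ be a stable Kirchberg algebra, and write $(\cQ,\tau)$ for $\cP^{\pinf}$. The homomorphism $\cM(B)\to\cM(\cQ\otimes B)$ sending $\theta\in\cM_g$ to $\tau_g\otimes\theta$ covers the identity of $\Gamma$. It is a weak equivalence by \eqref{eq:framed} and Lemma~\ref{lem:emb}(b). So every $\omega$-bundle with fibre $\cQ\otimes\hat B$ is isomorphic to $\tau\otimes a$ for some $\omega$-bundle $a$ with fibre $\hat B$. As $\cQ\otimes B\cong B$, it suffices to treat $\tau\otimes a$.

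A continuous map $\Psi\colon\cE\Gamma\to\Aut(\hat B)$ acts on $C_0(Z_k,F_k\otimes\hat B)$ by applying $\Psi(f_k(y))$ at the point $y$. This is compatible with the connecting maps, so it defines an automorphism $\Psi_*$ of $\cP\otimes\hat B$. The automorphisms
\[
\gamma_g=(\tau_g\otimes\id)\circ(a_g)_*
\]
make $\cP\otimes\hat B$ an $\omega$-algebra, which we call $C$.

The two projections $\cE\Gamma\times\cE\Gamma\to\cE\Gamma$ are equivariantly homotopic, so the two pull-backs of $a$ are isomorphic. That is, there is a continuous $T\colon\cE\Gamma\times\cE\Gamma\to\cM_1(B)$ with $T(gy,gz)a_g(z)=a_g(y)T(y,z)$. Let $\Phi(z)$ be $T(\,\cdot\,,z)_*$ followed by the inclusion $C\to C^{\pinf}$. This is a continuous family of nondegenerate embeddings $\cP\otimes\hat B\to C^{\pinf}$. They are $KK$-equivalences, preserve the $p_x$, and satisfy
\begin{equation}\label{eq:family}
\Phi(gz)\circ(\tau_g\otimes a_g(z))=\gamma_g\circ\Phi(z).
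\end{equation}
The matrix units $e_{x,y}$ identify $C^{\pinf}$ with $\hat B'$, where $B'=p_1C^{\pinf}p_1$. This Kirchberg algebra contains $\cP\otimes B$ nondegenerately, so it is stable.

Let $\mathcal J$ be the space of $p_x$-preserving $KK$-equivalences in $\Emb(\cP\otimes\hat B,\hat B')$, and $\mathcal I$ the space of $p_x$-preserving isomorphisms $\cQ\otimes\hat B\to\hat B'$. Restriction $\mathcal I\to\mathcal J$ is a weak equivalence by Lemma~\ref{lem:emb}(a) and \eqref{eq:framed}. The formula
\[
g(z,\varphi)=\bigl(gz,\ \gamma_g\,\varphi\,(\tau_g\otimes a_g(z))^{-1}\bigr)
\]
defines actions of $\Gamma$ on $\cE\Gamma\times\mathcal I$ and $\cE\Gamma\times\mathcal J$, because the terms involving $c$ cancel. The quotients are fibre bundles over $\cB\Gamma$, and the map between them is a fibrewise weak equivalence. By \eqref{eq:family} the second bundle has a section, hence so does the first. Such a section is an isomorphism from $\tau\otimes a$ to the constant bundle $C^{\pinf}$.
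\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}(i)]
After a homotopy, a given map $\cB\Gamma\to\cX_A$ lifts a normalised cocycle $\omega$. By Proposition~\ref{prop:bundles} it corresponds to an $\omega$-bundle with values in $\cM^0(A\otimes\cK)$. Let $\Phi$ be an isomorphism from it to a constant outer bundle $\gamma$. Conjugating $\gamma$, we may assume that $\Phi(z_0)=\id$ for some $z_0$. Then $\Phi$ takes values in $\cM^0$, and hence so does $\gamma$. By Lemma~\ref{lem:morita} and Proposition~\ref{prop:bundles}, $\gamma$ induces an injective kernel on $A$ with the given invariant.
\end{proof}

\subsection{Injectivity}
\begin{proof}[Proof of Theorem~\ref{thmA}(ii)]
Suppose two injective kernels have the same invariant. By \eqref{eq:fib} they have lifts $(\alpha,u)$ and $(\beta,u')$ with the same cocycle $\omega$. A homotopy between the two maps $\cB\Gamma\to\cX_A$ projects to a loop in $\Map(\cB\Gamma,K(\T,3))$. The fundamental group of this space is $H^2(\Gamma,\T)$. Each of its elements is the image of a path $\mu_t$ in $\Map(\cB\Gamma,|L|)$ from $1$ to a $2$-cocycle $\mu$, and $\mu_t\cdot(\beta,u')$ is a homotopy from $(\beta,u')$ to $(\beta,\mu u')$ over that loop. After replacing $u'$ by a suitable $\mu u'$ we may therefore assume that the loop is null-homotopic. By homotopy lifting, the two maps are then vertically homotopic.

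Let $C_\alpha$ and $C_\beta$ denote $\hat A$ with the actions $\hat\alpha$ and $\hat\beta$. Proposition~\ref{prop:bundles} gives $\Phi\colon\cE\Gamma\to\cM_1^0(A\otimes\cK)$ with
\[
\Phi(gz)(\hat\alpha_g\otimes\id)=(\hat\beta_g\otimes\id)\Phi(z).
\]
By Higson and Kasparov \cite{HK}, there is a (possibly graded) $\Gamma$-algebra $D$ that is $KK^\Gamma$-equivalent to $\C$ and is a $C_0(Z)$-algebra over a proper $\Gamma$-space $Z$. Since $\Gamma$ is torsion-free, $Z$ is free and maps equivariantly to $\cE\Gamma$. Applying $\Phi$ fibrewise over $Z$ gives an isomorphism of $\omega$-algebras
\[
\Phi_*\colon D\otimes\cK\otimes C_\alpha\to D\otimes\cK\otimes C_\beta .
\]
The exterior product with $1_{D\otimes\cK}$ is bijective on $KK^G$-groups. So $[\Phi_*]=1_{D\otimes\cK}\otimes x$ for a unique $x\in KK^G(C_\alpha,C_\beta)$, and $x$ is invertible. By Lemma~\ref{lem:eps}, $\eps(x)=x$. Non-equivariantly $\Phi$ is homotopic to a constant $\Phi(z_0)$, so $x$ has underlying class $[\Phi(z_0)]$ and fixes $[p_1]$. Theorem~\ref{thm:KP} gives $C_\alpha\cong C_\beta$, so the kernels are conjugate.
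\end{proof}

\subsection{Necessity of the hypotheses}
\begin{proof}[Proof of Theorem~\ref{thmA}(iii)]
The groups $\Aut(\cO_2)$ and $U(\cO_2)$ are weakly contractible, so $\cX_{\cO_2}\simeq K(\T,3)$ by \eqref{eq:fib}. It suffices to find an injective kernel with trivial obstruction that is not conjugate to that of $\beta=\id\otimes\delta$ on $\cO_2\otimes\cO\cong\cO_2$.

Let $\Gamma$ be non-amenable. A kernel induces an action on the central sequence algebra. For $\beta$ this action has an invariant state, since $\delta$ fixes the vacuum state. Choose a compact metrisable $\Gamma$-space $S$ with no invariant probability measure, and consider $\cO_2\otimes(C(S)^{\pinf})^{\otimes\infty}\cong\cO_2$. Its central sequence algebra contains $C(S)$ unitally and equivariantly, so it has no invariant state.

Now let $\Lambda\subset\Gamma$ have prime order $p$. Let $D$ be $\cO_2$ with $\Lambda$ acting through the gauge action by $p$-th roots of unity, so that $K_0(D\rtimes\Lambda)=K_0(\cO_{2^p})\neq0$. The induced algebra $\operatorname{Ind}_\Lambda^\Gamma D$ is $KK$-equivalent to $0$ and has $D$ as a $\Lambda$-invariant direct summand. So $(\operatorname{Ind}_\Lambda^\Gamma D)^{\pinf}\otimes\cK\cong\cO_2\otimes\cK$ carries an outer action whose crossed product by $\Lambda$ has nonzero $K$-theory. By Lemma~\ref{lem:morita} it defines a kernel on $\cO_2$. If this were conjugate to the kernel of $\beta$, the two stabilised $\Lambda$-actions would be cocycle conjugate, because $H^2(\Lambda,\T)=0$. But the crossed product for $\beta$ absorbs $\cO_2$ and has trivial $K$-theory.
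\end{proof}

\begin{rem}
Every stable Kirchberg algebra has the form $A\otimes\cK$ with $A$ unital and $[1_A]=0$. Then $\Out(A)=\Out(A\otimes\cK)$, so Theorem~\ref{thmA} also covers stable Kirchberg algebras.
\end{rem}

\section{Infinite loop space structures}\label{sec:loop}

We use the machine of \cite[Sections~1.5 and~3]{PT} in the following form. An $\bI$-FCP is a functor $F$ from finite sets and injections to spaces, with a commutative, associative and unital product $F([m])\times F([n])\to F([m+n])$. Suppose that $F([1])$ is connected and that all morphisms between nonempty sets induce weak equivalences. Then $F([1])$ is weakly equivalent to the infinite loop space of a connective spectrum, naturally in $F$. The sum of $a,b\in[T,F([1])]$ is the class whose image in $[T,F([2])]$ is the product of $a$ and $b$.

\begin{proof}[Proof of Theorem~\ref{thmB}]
(i) Tensoring the $\alpha_{ij}$ and the $u_{ijk}$ factorwise makes $[n]\mapsto\cX_{A^{\otimes n}}$ an $\bI$-FCP. The same applies to the Duskin nerves of the three crossed modules.

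Let $\cG$ be one of these, and $U$ the corresponding group $U(A)$, $PU(A)$ or $\wU(A)$. By \cite[Theorem~4.9]{GIP} and \cite[Section~1.4]{PT}, $\Omega\cB^D\cG$ is the homotopy orbit space of $U$ acting on $\Aut(A)$. As $\Aut(A)$ is contractible \cite[Theorem~2.3]{DP}, we get naturally
\begin{equation}\label{eq:pi}
\pi_k(\cB^D\cG)\cong\pi_{k-2}(U),
\end{equation}
where the right-hand side is $0$ for $k<2$. The maps $U(A)\to U(A\otimes A)$ and $PU(A)\to PU(A\otimes A)$ are weak equivalences \cite[Section~2]{PT}, hence so is the map on $\wU$. Thus the machine applies to the three crossed modules, and by \eqref{eq:fib} also to $\cX_A$. By \eqref{eq:pi}, $\tilde g_A\to g_A$ is the $3$-connected cover. The maps in \eqref{eq:fib} are maps of $\bI$-FCPs, which gives the first fibre sequence.

Assume for a moment that $U(A)$ is connected. Then $K_0^\#(A)$ is the preimage of $\T$ in $\wU(A)$. It is central and fixed by $\Aut(A)$. Repeat Definition~\ref{def:X} with $\wU(A)$ in place of $U(A)$, and constants in $K_0^\#(A)$. Since
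\[
C(\Delta^q,\wU(A))/K_0^\#(A)=C(\Delta^q,U(A))/\T,
\]
the resulting space maps to $\cX_A$ by a weak equivalence. The analogue of \eqref{eq:fib} is therefore a fibre sequence
\begin{equation}\label{eq:tob}
\cB^D\wcG_A\to\cX_A\to K(K_0^\#(A),3)
\end{equation}
with $3$-connected fibre. By the definition of $\tob$ in \cite{Iz}, the second map sends $\Inv$ to $\tob$. For $A=\C$ we obtain $\cX_\C\simeq K(\R,3)$.

Return to general $A$. The simplicial abelian group $X_\C$ acts freely on $X_A$ by multiplying the $u_{ijk}$. The quotient is the levelwise singular Duskin nerve of $P\cG_A$. Indeed, a simplex of this nerve lifts to unitaries whose defect is a $C(\Delta^q,\T)$-valued $3$-cocycle on $\Delta^p$, and such a cocycle is a coboundary. Two preimages differ by a unique simplex of $X_\C$. This gives the second fibre sequence.

For additivity, let $\psi\colon A\to A\otimes A$ be an isomorphism and $l\colon\cX_A\to\cX_{A\otimes A}$ the equivalence given by tensoring with the identity. We need $l\simeq\psi_*$. Put $r=\psi_*^{-1}l$. Then $r^2$ and $r$ differ by conjugation with an automorphism of $A$. As $\Aut(A)$ is connected, $r^2\simeq r$. Since $r$ is an equivalence, $r\simeq\id$.

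(ii) Combine (i) with Theorem~\ref{thmA}(ii).

(iii) The case $A=\C$ was treated above. Otherwise $K_1(A)=0$, and $R=K_0(A)$ is zero or a subring of $\mathbb Q$ \cite[Proposition~5.1]{TW}. Moreover $\pi_kU(A)=K_{k+1}(A)$ (see \cite{DP}). By \eqref{eq:pi}, $g_A$ is $2$-connected, $\pi_3g_A=R$, and all its homotopy groups are $R$-modules. So $g_A$ is $R$-local, and the map $\Sigma^3H\Z=g_\C\to g_A$ factors through $\Sigma^3HR$. The resulting map is an isomorphism on $\pi_3$. Hence $g_A\simeq\Sigma^3HR\vee\tilde g_A$, with $g_\C$ mapping into the first summand.

Both $g_\C\to x_\C$ and $g_A\to x_A$ have cofibre $\Sigma^3H\T$. So $x_A$ is the homotopy pushout of $g_A\leftarrow g_\C\to x_\C$, and
\[
x_A\simeq\Sigma^3H\bigl((R\oplus\R)/\Z(1,-1)\bigr)\vee\tilde g_A .
\]
By \eqref{eq:tob} the first summand is $\Sigma^3HK_0^\#(A)$, and the projection onto it computes $\tob$. Surjectivity of $\tob$ now follows from Theorem~\ref{thmA}(i).

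Finally, $[\cB\Gamma,\cB^D\cG_A]=\bar E^1_A(\cB\Gamma)$ by \cite[Theorem~4.15]{GIP}, with both sums given by the tensor product. The splitting of $g_A$ identifies $\tilde g_A^0(\cB\Gamma)$ with the kernel of the primary obstruction $\delta_1$. Now apply (ii).
\end{proof}

\begin{rem}
For $A=\cO_\infty$ the map $x_\C\to x_A$ is the inclusion of the first summand. Hence, for amenable torsion-free $\Gamma$,
\[
\cF_{\cO_\infty}(\Gamma)\cong H^3(\Gamma,\R)\oplus[\cB\Gamma,\cB^DP\cG_{\cO_\infty}].
\]
So \eqref{eq:GIP} forgets exactly $H^3(\Gamma,\R)$, and $\cX_A$ cannot be replaced by $\cB^DP\cG_A$ in Theorem~\ref{thmA}(ii).
\end{rem}

\section{Appendix (Proofs of lemmas)}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:emb}}]
Let $T$ be a finite complex. By Kirchberg's classification \cite[Theorems~A and~B]{Ga}, every class in $KK(D,C(T,B))$ comes from a full $*$-homomorphism $\varphi$, unique up to asymptotic unitary equivalence. If $D=B$ and the class is invertible at every point of $T$, it comes from a map $T\to\Aut(B)$; see \cite{Da}.

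As $D$ is stable, the full Hilbert module $\overline{\varphi(D)C(T,B)}$ is isomorphic to a countably infinite sum of copies of itself, and hence to $C(T,B)$ \cite{MP}. So $\varphi$ may be taken nondegenerate, that is, a map $T\to\Emb(D,B)$. Since $U(C(T,B))$ is connected, asymptotic unitary equivalence gives a homotopy in $\Emb(D,B)$, or in $\Aut(B)$ if both ends lie there. Thus $[T,\Emb(D,B)]=KK(D,C(T,B))$, and $[T,\Aut(B)]$ is the set of pointwise invertible classes in $KK(B,C(T,B))$.

It follows that the maps in (a) and (b) are bijective on $[T,-]$ for all finite $T$. Their sources are torsors over topological groups, so their components are simple. Taking $T=S^1\vee S^n$ shows that the components of the targets are simple too. Hence free and based homotopy classes of spheres agree, and the maps are weak equivalences.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:morita}}]
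By \eqref{eq:fib} it suffices to treat $Y_A\to Y^0_{A\otimes\cK}$, and we may do so for each fixed $q$. There it is the nerve of a map of discrete crossed modules, so we must show that this map is bijective on kernels and cokernels. Both kernels are $C(\Delta^q,\T)$. A unitary implementing $\theta\otimes\id$ commutes with $1\otimes\cK$ and so lies in $C(\Delta^q,A)\otimes1$. This gives injectivity on cokernels.

Given $\theta\colon\Delta^q\to\Aut^0(A\otimes\cK)$, pure infiniteness provides a partial isometry $r\in C(\Delta^q,A\otimes\cK)$ from $1\otimes e_{11}$ to $\theta(1\otimes e_{11})$. Then $w=\sum_i\theta(1\otimes e_{i1})\,r\,(1\otimes e_{1i})$ is a unitary multiplier. The automorphism $\Ad(w^*)\theta$ fixes $1\otimes\cK$, so it has the form $\theta'\otimes\id$. This gives surjectivity. The case $q=0$ is the statement about $\Out(A)$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:pi}}]
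Let $\pi$ be a faithful nondegenerate representation of $C$ of infinite multiplicity on a separable Hilbert space $\mathcal H$, and regard $\sE_0=\mathcal H\otimes C$ as a correspondence via $\pi\otimes1$. Let $\sE$ be the module of square-summable functions $\xi\colon G\to\sE_0$ with $\xi(g[h])=v_h^*\xi(g)v_h$, where
\[
(a\xi b)(g)=\gamma_g^{-1}(a)\,\xi(g)\,\gamma_g^{-1}(b),\qquad\langle\xi,\eta\rangle=\sum_{gN\in G/N}\gamma_g\langle\xi(g),\eta(g)\rangle .
\]
Left translation makes $\sE$ a $G$-correspondence on which $[h]$ acts by $\xi\mapsto v_h\xi v_h^*$. Hence its Toeplitz algebra $\mathcal T$ is an $\omega$-algebra, and it contains $C$ nondegenerately.

As a correspondence, $\sE$ is $(\bigoplus_{x\in\Gamma}\mathcal H)\otimes C$ with left action $\bigoplus_x\pi\gamma_x^{-1}$. This representation is faithful and contains no nonzero compact operator. So $\mathcal T$ is simple and nuclear; see \cite[Theorem~2.8]{Ku}, \cite[Section~2]{Me} and \cite[Section~2]{Kit}. The inclusion of $C$ is a $KK^G$-equivalence \cite{Pi}.

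Put $C^{\pinf}=\mathcal T\otimes\cO$. For $g\neq1$ the automorphism $\delta_g$ moves a central sequence of $\cO$ \cite[Lemma~2]{Na}, so $g$ is outer on $C^{\pinf}$. For $\Gamma$-algebras take $N$ trivial.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:eps}}]
Taking the Kasparov product with the identity, we may assume that all cycles and homotopies have nondegenerate left action. For $a\in C$ and $n=[h]$ we have
\[
(\sigma_nT\sigma_n^*-T)a=v_h^*(n\cdot T-T)v_ha+v_h^*[T,v_ha]-[T,a].
\]
This is compact and norm continuous in $h$. So $T$ is a locally compact perturbation of $\int_N\sigma_nT\sigma_n^*\,dn$, which commutes with $P$. As $P$ commutes with $C$ and with $G$, the pair $(P\sE,PTP)$ is a cycle. The construction applies to homotopies, and it is clearly idempotent. For $\Gamma$-algebras, $N$ acts trivially on $P\sE$.

On interior and exterior tensor products, $\sigma$ is the tensor product of the representations on the factors. This gives (b), and (a) for $x\circ y$. Let $x$ be the class of $\sF$ and $y$ that of $(\sE,T)$. Then $y\circ x$ is represented by any $T$-connection on $\sF\otimes\sE$. Its compression by $1\otimes P$ is a $PTP$-connection, which proves the remaining part of (a).
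\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:abs}}]
Let $(\beta,u)$ be the lift on $B$, and let $F=B_{\mathcal U}\cap B'$ for a free ultrafilter $\mathcal U$. The $\beta_g$ induce a genuine action on $F$. The algebra $F$ is purely infinite and simple \cite[Proposition~3.4]{KP}, and each $g\neq1$ acts on it by an outer automorphism \cite[Lemma~2]{Na}. By \cite[Lemma~1.1]{Kis} (see \cite[Lemma~3]{Na}), every nonzero projection of $F$ has nonzero subprojections $p$ with $\|p\beta_g(p)\|$ arbitrarily small. Iterating over $g$ and applying a diagonal argument, we find a nonzero projection $p\in F$ with $p\beta_g(p)=0$ for all $g\neq1$. Choose isometries $t_n\in F$ with orthogonal ranges below $p$. Then $s_{g,n}\mapsto\beta_g(t_n)$ defines a unital equivariant map $\eta\colon\cO\to F$.

The two factor embeddings $\cO\to\cO\otimes\cO$ have the same $KK^\Gamma$-class. By Theorem~\ref{thm:GS}(b) they are approximately conjugate by approximately invariant unitaries. Apply $\eta\otimes\id$ to these unitaries and lift. We get $y_k\in U(B\otimes\cO)$ with
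\[
[y_k,b\otimes1]\to0,\qquad(\beta_g\otimes\delta_g)(y_k)-y_k\to0,\qquad\operatorname{dist}(y_k^*dy_k,B\otimes1)\to0
\]
for all $b\in B$, $g\in\Gamma$ and $d\in B\otimes\cO$.

Now $\hat y_k=\sum_x(\beta_x\otimes\delta_x)(y_k)\otimes e_{x,x}$, so $\hat y_k-y_k\otimes1\to0$ strictly. Hence the invariant unitaries $\hat y_k$ asymptotically commute with $j_0(\hat B)$, and they asymptotically conjugate every element of $\hat B\otimes\cO$ into it. The one-sided intertwining argument \cite[Proposition~2.3.5]{Ro}, run with these multipliers, gives a subsequence along which $\Ad(\hat y_{k_1}\cdots\hat y_{k_n})j_0$ converges to an isomorphism. Let $\theta$ be its inverse.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:P}}]
Choose a simplicial complex $K\simeq\cB\Gamma$ with vertices $1,2,\dots$, and let $K_n$ be the full subcomplex on the first $n$ of them. Consider the open set
\[
U_n=\bigl\{t\in\R^n:\max_it_i>0\text{ and }\{i:t_i\geq0\}\text{ is a simplex of }K\bigr\}
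\]
and the map $r_n\colon U_n\to K_n$, $r_n(t)=t^+/\|t^+\|_1$, where $t^+$ is the coordinatewise positive part. The map $(x_i)\mapsto(x_i-\frac1{n+1})$ is a homotopy inverse of $r_n$, with linear homotopies on both sides. We have $U_n\times Q\subset U_{n+2}$, and there $r_{n+2}(t,s)=r_n(t)$.

Let $Z_k$ be the pull-back of the universal cover $\widetilde K$ along $r_{2k+1}$. Let $f_k$ be its map to $\widetilde K$, followed by a fixed equivariant map $\widetilde K\to\cE\Gamma$. Put $F_k=C_0(\R)\otimes M_{2^k}$. The unitary $(Q\times\R)^+\cong S^3\cong SU(2)$, normalised to be $1$ at infinity, defines a $*$-homomorphism $C_0(\R)\to C_0(Q\times\R)\otimes M_2$ that is an isomorphism on $K$-theory. This gives the connecting maps.

The limit $\cP$ is nuclear and lies in the bootstrap class. Each $Z_k$ is a parallelised manifold of odd dimension, so Poincar\'e duality identifies $K_*(C_0(Z_k,F_k))$ with the compactly supported $K$-homology $K_*(Z_k)$. Up to sign, the connecting maps become those induced by $Z_k\to Z_{k+1}$. Since $Z_k$ is homotopy equivalent to the preimage of $K_{2k+1}$ in $\widetilde K$, compatibly in $k$, we obtain $K_*(\cP)\cong K_*(\widetilde K)=K_*(\mathrm{pt})$. By the UCT, $\cP$ is $KK$-equivalent to $\C$.
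\end{proof}

\end{document}
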